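\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\imag}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SL}{\mathrm{SL}}

\title{An Asymptotic Cubic Moment and a Logarithmic Weyl Bound for All Characters of Cube-Free Conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every primitive character $\chi$ of cube-free conductor $q$ we prove an asymptotic formula for the cubic moment of $L(1/2,f\otimes\chi)$ over cusp forms of level $q$, character $\overline\chi^2$ and any fixed even weight, including weight two. No average over $\chi$ is needed. Off the critical line we obtain secondary main terms with a power saving. The method also gives $L(1/2,\chi)\ll q^{1/6}\log q$.
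\end{abstract}

\maketitle

\section{Introduction}

Let $\chi$ be a primitive Dirichlet character of conductor $q$, and let $f$ be a holomorphic Hecke cusp form of even weight $\kappa$, level $q$ and central character $\overline\chi^2$. Then $f\otimes\chi$ is a newform of level $q^2$ with trivial central character and root number $\epsilon=i^\kappa\chi(-1)$. Its central value is non-negative by work of Waldspurger and Guo \cite{Guo}; see \cite[\S2]{PY1}.

For quadratic $\chi$, odd square-free $q$ and $\kappa\ge12$, Conrey and Iwaniec \cite{CI} showed that the sum of $L(1/2,f\otimes\chi)^3$ over $f$ is $O(q^{1+\varepsilon})$. Young \cite{Y} made this uniform in the weight. Petrow \cite{Pe} reached $\kappa\ge2$ and replaced $q^\varepsilon$ by explicit factors. Up to powers of $\log(\nu(q)+1)$, where $\nu(q)$ counts the prime factors of $q$, his bound for the harmonic average is
\begin{equation}\label{petrow}
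C^{\nu(q)}(\log q)^4\quad(\kappa\ge4),\qquad C^{\nu(q)}(\log q)^5\quad(\kappa=2).
\end{equation}
Petrow and Young \cite{PY1,PY2} treated non-quadratic characters, with a loss of $q^\varepsilon$.

The expected size of the average is $(\log q)^3$ \cite{CFKRS}. Petrow's Motohashi-type formula contains this main term, but the bound \eqref{petrow} for its dual moment is larger. Recently Mujdei \cite{Mu} proved an asymptotic formula with a power saving for prime power conductors, after an extra average over $\chi$. In this paper we evaluate the moment for each individual $\chi$ of cube-free conductor, quadratic or not.

Let $\mathscr F$ be an orthonormal basis of $S_\kappa(q,\overline\chi^2)$ consisting of eigenforms of the Hecke operators prime to $q$. Write $a_f(1)$ for the first Fourier coefficient, and set
\begin{gather*}
\omega_f=(4\pi)^{1-\kappa}\Gamma(\kappa-1)|a_f(1)|^2,\qquad L_\infty(s)=(q/2\pi)^s\Gamma(\kappa/2+s),\\
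M(\alpha)=\sum_{f\in\mathscr F}\omega_f\prod_{j=1}^3L_\infty(\alpha_j)L(\tfrac12+\alpha_j,f\otimes\chi).
\end{gather*}
For a vector of signs $\tau$, let $\epsilon_\tau$ be $\epsilon$ raised to the number of negative entries. The predicted main term is
\[
\mathcal P(\alpha)=\sum_{\tau\in\{\pm1\}^3}\epsilon_\tau MT(\tau\alpha),\qquad
MT(\alpha)=\prod_jL_\infty(\alpha_j)\prod_{i<j}\zeta_q(1+\alpha_i+\alpha_j),
\]
where $\zeta_q$ is $\zeta$ without its Euler factors at $q$. The poles along $\alpha_i=\pm\alpha_j$ cancel. If $\epsilon=1$, then
\[
\mathcal P(0)=\frac83\,\Gamma(\kappa/2)^3\Big(\frac{\phi(q)}q\log q\Big)^3\Big(1+O\Big(\frac{\log\log q}{\log q}\Big)\Big).
\]

\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ with the following property. Let $\chi$ be any primitive character of cube-free conductor $q>1$, and let $\kappa\ge2$ be even. Suppose $|\real\alpha_j|\le R/\log q$ and $|\imag\alpha_j|\le R$, and suppose $\alpha=0$ if $\kappa=2$. Then
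\[
M(\alpha)=\mathcal P(\alpha)+O_{\kappa,R}\big(e^{-c_0\nu(q)}(\log q)^2(\log\log q)^4\big).
\]
\end{theorem}

Thus $M(0)\sim\mathcal P(0)$ whenever $\epsilon=1$, and the loss $C^{\nu(q)}$ in \eqref{petrow} has become a gain. If $\nu(q)\ge(4/c_0)\log\log q$, the error is $O(1/\log q)$ and every predicted lower order term is confirmed. The shifts may also be taken a fixed distance from the critical line.

\begin{theorem}\label{offline}
There are absolute constants $\sigma_0,C_0>0$ such that for $\chi$ as above, $\kappa\ge4$, $0<\sigma\le\sigma_0$, $|\real\alpha_j|\le\sigma$ and $|\imag\alpha_j|\le R$,
\[
M(\alpha)=\mathcal P(\alpha)+O_{\kappa,R,\sigma}(q^{C_0\sigma^2}).
\]
\end{theorem}

At $\alpha=(\sigma,\sigma,\sigma)$ with $\sigma$ small, this saves a power of $q$ against both the leading term $q^{3\sigma}$ and the secondary terms $q^{\sigma+o(1)}$.

A newform of level $N\mid q$ has weight $\omega_f\gg\phi(q)q^{-2}(\log2N)^{-3}$, by the standard upper bound for its Petersson norm. Positivity and Theorem \ref{main} therefore give the following.

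\begin{corollary}
Let $\chi$ be as above, and let $f$ be a newform of weight $\kappa\ge2$, level $N\mid q$ and character $\overline\chi^2$. Then $L(1/2,f\otimes\chi)\ll_\kappa q^{1/3}(\log q)(\log 2N)$.
\end{corollary}

Our treatment of weight two involves the non-holomorphic spectrum. As a by-product it removes the $q^\varepsilon$ from the Weyl bound of \cite{CI,PY1}.

\begin{corollary}\label{dirichlet}
For every primitive $\chi$ of cube-free conductor $q>1$ and real $t$, we have $L(1/2+it,\chi)\ll_tq^{1/6}\log q$.
\end{corollary}

One expects a power saving in Theorem \ref{main} for every conductor. We do not prove this. The dual moment is a sum over four integers, and we find no cancellation when all four are within a factor $\exp(\sqrt{\log q})$ of $\sqrt q$. Our estimates for complete sums also require $q$ to be cube-free.

The proof starts from a relative trace formula for the twisted second moment, in the spirit of \cite{RR}. Frolenkov \cite{Fr} also derives a cubic moment from a second moment. Away from the balanced range we bound a high Schatten norm, and use dilations to give a large singular value high multiplicity. Trace methods were applied to Kloosterman matrices by Shkredov \cite{Sh}, Pascadi \cite{Pa} and Blomer--Pascadi \cite{BP}. The use of multiplicity follows Sarnak and Xue \cite{SX}, and the dilations are a form of amplification \cite{DFI}. In the balanced range we combine equidistribution of Hecke points \cite{COU} with a majorant of the kind used for $k$-wise independent random variables \cite{BGP}.

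Throughout, $q$ is large, $\LL=\log q$ and $\nu=\nu(q)$. The positive constants $c_0,C_0$ may change between occurrences. We write $\|\cdot\|_n$ for the Schatten norms of a matrix and $R_q$ for the Ramanujan sum.

\section{Standard Initial Steps}

For an integral matrix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with determinant $h$, define
\[
K(\gamma)=K(a,b,c,d)=\frac1q\sum_{x\bmod q}\chi(xh)\,\overline\chi\big((ax-b)(cx-d)\big).
\]
This factors over the prime powers dividing $q$. Let $\PP_q=\PP^1(\Z/q\Z)$.

\begin{lemma}\label{K}
\begin{enumerate}
\item $K$ is real. It is unchanged on scaling a row or column by a unit, on exchanging $a$ and $d$, and on exchanging $b$ and $c$. Exchanging the rows multiplies it by $\chi(-1)$.
\item If $(ad,q)=1$, then $K(a,b,0,d)=\chi(-1)R_q(b)/q$.
\item $K(a,b,c,d)=q^{-1}\sum_{c',d'\bmod q}K(a,b,c',d')\,e((c'd-d'c)/q)$.
\item As a function of its two rows, $K$ is a matrix $K(t,t')$ on $\PP_q$ with $K^*=\chi(-1)K$. For each $p\mid q$, its sums over the fibres of $\PP_q\to\PP_{q/p}$ vanish.
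\end{enumerate}
\end{lemma}

\begin{proof}
We may take $q$ to be a prime power. Scaling and exchanging rows are immediate. For the other exchanges we may then assume $a=d=1$, and substitute $x\mapsto1/x$. The substitution $y=(ax-b)/(cx-d)$ gives $K(a,b,c,d)=\overline{K(d,b,c,a)}$, so $K$ is real. Part (2) is the identity $\sum_x\chi(x)\overline\chi(x-b)=R_q(b)$.

Fix $x$ with $ax-b$ a unit. Then $s=cx-d$ and $h$ are linear coordinates on the second row, and the summand is a multiple of $\chi(h)\overline\chi(s)$. Also $c'd-d'c=\pm(s'h-h's)/(ax-b)$. Evaluating two Gauss sums gives (3), and the primitivity of $\chi$ gives (4).
\end{proof}

We now allow any even $\kappa\ge0$. Let $k$ be smooth on $|\z|\ge2$ with $k(e^{i\theta}\z)=e^{-i\kappa\theta}k(\z)$. Then $k\big((z-\overline w)/(i\sqrt{\imag z\imag w})\big)$ is a point-pair invariant of weight $\kappa$. Let $\widehat k$ be its Selberg transform \cite{Hej}. We write $k\prec g$ if $|\z|^j\nabla^jk\ll_jg$ for all $j\ge0$.

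Let $F$ run over an orthonormal Hecke basis of the spectrum of weight $\kappa$, level $q$ and character $\overline\chi^2$, with spectral parameters $t_F$. Sums over $F$ include the Eisenstein integrals. The function
\[
\Pi_F(y)=q^{-1/2}\sum_{x\bmod q}\overline\chi(x)F\big((x+iy)/q\big)
\]
decays rapidly at $0$ and $\infty$. We write $\widetilde\Pi_F$ for its Mellin transform. If $k\prec|\z|^{-3}$ and $(h,q)=1$, then
\begin{equation}\label{pretrace}
\sum_F\widehat k(t_F)\lambda_F(h)\chi(h)\Pi_F(y_1)\overline{\Pi_F(y_2)}
=\frac{\chi(-1)}{2\sqrt h}\sum_{\det\gamma=h}K(\gamma)\,k\Big(\frac{ay_1+dy_2-i(b-cy_1y_2)}{\sqrt{hy_1y_2}}\Big).
\end{equation}
To see this, apply the pre-trace formula at $z=(x+iy_1)/q$, $w=(-x'+iy_2)/q$. It is a sum over $\left(\begin{smallmatrix}a_0&b_0\\qc&d_0\end{smallmatrix}\right)$ of determinant $h$, weighted by $\overline\chi^2(a_0)$. Put $a=a_0+cx'$, $d=d_0+cx$ and $b=qb_0+a_0x+d_0x'+cxx'$. Then $\gamma$ runs over the matrices of determinant $h$ with $x'(cx-d)\equiv ax-b\pmod q$, and $a_0(d-cx)\equiv h$. Summing against $\chi(-hx')\overline\chi(x)/q$ produces $\chi(-1)K(\gamma)$.

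Call a family $k_u$, holomorphic in $-1/4\le\real u\le3$, \emph{admissible} if
\[
k_u\prec e^{-|u|}|\z|^{-2}(1+|\z|^2/T)^{-1/2}\qquad\text{for some }1\le T\le(e^\nu\LL)^5.
\]
With $\varrho(u)=(u-\alpha_3)^{-1}+\epsilon(u+\alpha_3)^{-1}$, set
\[
M(k;\alpha)=\sum_F\widetilde\Pi_F(\alpha_1)\overline{\widetilde\Pi_F(\overline{\alpha_2})}\,\frac1{2\pi i}\int_{(3)}\widehat k_u(t_F)q^uL(\tfrac12+u,F\otimes\chi)\varrho(u)\,du.
\]
The Bergman kernel of weight $\kappa$ is $\frac{\kappa-1}{4\pi}(2/\z)^\kappa$. For $\kappa\ge4$ the family
\begin{equation}\label{hol}
k_u^{\rm hol}=(2\pi)^{-u}\Gamma(\kappa/2+u)\Gamma(\kappa)\z^{-\kappa}
\end{equation}
is admissible with $T=1$, and the functional equation gives $M(k^{\rm hol};\alpha)=M(\alpha)$.

\section{The Main Terms}

Put $\beta=\alpha_1-\alpha_2$ and $\beta'=\alpha_1+\alpha_2$. Let $\varphi_r(\xi)$ be the Fourier transform of $x\mapsto k_u(r+1/r-ix)$, and define
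\begin{multline*}
\mathcal Z(\alpha_1,\alpha_2,u)=2q^{\beta'+u}\zeta_q(1+\beta')\zeta_q(1+\alpha_1+u)\zeta_q(1+\alpha_2+u)\\
\times\int_0^\infty\!\!\int_\R\varphi_r(\xi)|\xi|^{\beta'}r^\beta\,d\xi\,\frac{dr}r.
\end{multline*}
For $|\real\alpha_j|\le1/4$, the double integral is holomorphic and $O(e^{-|u|})$ as soon as $k_u\prec e^{-|u|}|\z|^{-3/2}$. Let $\mathcal R(k;\alpha)$ be the sum of the residues, in $-1/4<\real u<3$, of
\[
\varrho(u)\sum_{\tau\in\{\pm1\}^2}\epsilon_\tau\mathcal Z(\tau_1\alpha_1,\tau_2\alpha_2,u).
\]
When $abcd\ne0$, put $y=\frac14\log|ad/bc|$ and $\delta=h/\sqrt{|abcd|}=\pm e^{2y}\pm e^{-2y}$.

\begin{proposition}\label{formula}
Let $k$ be admissible and $1/\LL\le\sigma\le1/100$. Suppose $|\real\alpha_j|\le\sigma$, $\alpha_j\ll1$ and $|\alpha_1\pm\alpha_2|\ge1/\LL$. Then $M(k;\alpha)=\mathcal R(k;\alpha)+\mathcal D+O(q^{-1/5})$, where
\begin{equation}\label{dual}
\mathcal D=\sum_{\substack{abcd\ne0\\h>0}}\frac{K(\gamma)}{\sqrt{|abcd|}}\Big|\frac da\Big|^{\beta/2}\Big|\frac bc\Big|^{\beta'/2}\frac1{2\pi i}\int_{(3)}J_u(y)\Big(\frac qh\Big)^u\varrho(u)\,du.
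\end{equation}
Here $J_u$ depends on the signs of $a,b,c,d$, is holomorphic in $u$, and satisfies
\begin{equation}\label{J}
\min(1,\delta)^jJ_u^{(j)}(y)\ll_je^{-|u|}m(\delta),\qquad m(\delta)=\min(1,\delta T,1/\delta)^{1/2}.
\end{equation}
Moreover $\mathcal R(k^{\rm hol};\alpha)=\mathcal P(\alpha)$ for every $\kappa\ge2$.
\end{proposition}

\begin{proof}
Take the Mellin transform of \eqref{pretrace} in $y_1=rs$ and $y_2=s/r$, at first with $|\real\alpha_2|<\real\alpha_1$. When $abcd\ne0$, rescale $r$ by $|d/a|^{1/2}$ and $s$ by $|b/c|^{1/2}$. This gives the terms of \eqref{dual}, with
\[
J_u(y)=\frac{\chi(-1)}\delta\iint k_u(\z)r^\beta s^{\beta'}\frac{dr\,ds}{rs},\qquad
\z=\frac{e^y(\pm r\pm r^{-1})+ie^{-y}(\pm s\pm s^{-1})}{\sqrt\delta}.
\]
We have $|\z|^2=2+\delta^{-1}\big(e^{2y}(r^2+r^{-2})+e^{-2y}(s^2+s^{-2})\big)$ and $\min(1,\delta)^j\partial_y^j\z\ll|\z|$. These imply \eqref{J}, and the absolute convergence of \eqref{dual}.

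For the terms with $c=0$, use Lemma \ref{K}(2) and Poisson summation in $b$. After rescaling $r$, the sum over $b$ becomes
\[
\frac Sq\sum_{(n,q)=1}\varphi_r(nS/q),\qquad S=s\sqrt h.
\]
Its Mellin transform converges for $\real\beta'>0$. Multiplying by $h^{-1/2}(q/h)^u$ and summing over $h=ad$ gives $\mathcal Z(\alpha_1,\alpha_2,u)$. The term $b=0$ is the limit of the displayed sum as $S\to0$. If it is omitted, the transform converges for small negative $\real\beta'$ and gives the continuation of the same expression.

The summand of \eqref{pretrace} is multiplied by $\epsilon$ under each of the substitutions
\[
y_2\mapsto1/y_2,\ \gamma\mapsto(c,d,-a,-b)\qquad\text{and}\qquad y_1\mapsto1/y_1,\ \gamma\mapsto(-b,a,-d,c).
\]
Hence the classes $\{c=0\}$, $\{a=0\}$, $\{d=0\ne a\}$, $\{b=0\ne c\}$ give the terms $\tau=(+,+)$, $(+,-)$, $(-,+)$, $(-,-)$ respectively. Continue analytically in $\alpha$, and move the $u$-contour in these terms to $\real u=-1/4$. The formula follows.

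For \eqref{hol}, a beta integral gives $\mathcal Z(\alpha_1,\alpha_2,u)=MT(\alpha_1,\alpha_2,u)$. The poles at $u=\pm\alpha_3$ contribute $\mathcal P(\alpha)$. Those at $\pm\alpha_1$ and $\pm\alpha_2$ cancel in pairs, since $\varrho(-u)=-\epsilon\varrho(u)$.
\end{proof}

\section{A Character Sum}

In this section $q=p^e$ with $e\le2$. In the coordinate $t=b/a$ on $\PP_q$, put
\[
K_s(t,t')=K(t-s,t'-s)=\frac1q\sum_x\chi\Big(\frac{(x-s)(t'-t)}{(x-t)(x-t')}\Big),
\]
where terms with a non-unit factor are omitted. The \emph{new space} in $\ell^2(\PP_q)$ is the orthogonal complement of the functions of lower level.

\begin{proposition}\label{local}
\begin{enumerate}
\item The operator norm of $K$ is $O(1)$.
\item Let $p$ be large, and let $x$ be a uniformly random singular value of $K$ on the new space. Then $\EE(1-x)_+\ge1/4$ and $\EE\max(x,x^5)\le12\,\EE(1-x)_+$.
\item Let $n\ge8$. Call $s_i$ \emph{isolated} if $s_i\not\equiv s_j\pmod p$ for all $j\ne i$. If more than half of $s_1,\dots,s_n$ are isolated, then $|\Tr(K_{s_1}\cdots K_{s_n})|\le n^{C_0n}$.
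\end{enumerate}
\end{proposition}

We may assume $p$ odd. In (2), it suffices to show that the law of $x$ tends, uniformly in $\chi$, to one of the following.
\begin{itemize}
\item The density $\pi^{-1}\sqrt{4-x^2}$ on $[0,2]$. Here $\EE x^5=1024/(105\pi)$, $\EE\max(x,x^5)<3.5$ and $\EE(1-x)_+>0.3$.
\item The equal mixture of $0$ and $|2\cos\theta|$, with $\theta$ uniform. Here $\EE x^5=256/(15\pi)$, $\EE\max(x,x^5)<5.7$ and $\EE(1-x)_+>1/2$.
\end{itemize}

\begin{proof}[Proof for $e=1$]
We work over an arbitrary extension $\F$ of $\F_p$, of order $Q$, composing $\chi$ with the norm. Lemma \ref{K} still holds. Deleting the row and column at $\infty$ is a change of bounded rank and norm, so we regard $K$ as a matrix on $\F$.

The function $-QK(1,\lambda)$ is the trace function of a twisted hypergeometric sheaf $\mathcal H$ on $\PP^1\setminus\{0,1,\infty\}$. By \cite[Theorem 8.4.2]{K2}, it is tame, geometrically irreducible, of rank two and pure of weight one. Its monodromy at $0$ is a non-trivial unipotent, so its monodromy group contains $\SL_2$. Its monodromy at $1$ is non-scalar, with characters $\chi,\overline\chi$.

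In particular the entries of $K$ are $O(Q^{-1/2})$. On $\F^\times$ its eigenvalues are $\sum_\lambda K(1,\lambda)\psi(\lambda)$ for multiplicative characters $\psi$. By Deligne \cite{De} these have modulus at most $2$, which proves (1).

The perverse sheaf $\mathcal H(1)[1]$ on $\mathbb G_m$ has Tannakian dimension two. It is geometrically self-dual, since $K$ is real and $K(1,1/\lambda)=\pm K(1,\lambda)$. Its only singularity is at $1$, so it is isomorphic to no non-trivial multiplicative translate. It is therefore Lie-irreducible \cite[Corollary 8.3]{K4}. Its geometric Tannakian group is thus $\SL_2$, as is its arithmetic group after a constant twist. Katz's equidistribution theorem for varying fields \cite[Theorem 28.1]{K4} gives the first law above.

For (3), let four isolated entries vary over $\F$, fix the others, and call the trace $\mathcal T(s)$. We first show that
\begin{equation}\label{meansq}
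\EE_{s\in\F^4}|\mathcal T(s)|^2\ll_n1.
\end{equation}
Let $N=\EE_{s\in\F}K_s\otimes K_s$. The left side equals $\Tr(NB_1NB_2NB_3NB_4)$ with $\|B_j\|\ll_n1$, so it is $O_n(\|N\|_4^4)$. By Lemma \ref{K}(3), the Fourier transform conjugates $K_s$ to $\pm K(u,v)e_\F(s(u-v))$, where $e_\F$ is an additive character. Hence
\[
\|N\|_4^4=\sum_{d,v,v'}\Big|\sum_uK(u,v)K(u-d,v-d)K(u,v')K(u-d,v'-d)\Big|^2.
\]
Suppose $0,d,v,v'$ are distinct. The four sheaves in $u$ then have non-scalar monodromy at the four different pairs $\{0,v\}$, $\{d,v\}$, $\{0,v'\}$, $\{d,v'\}$ of finite points. By the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{K2}, their joint monodromy contains $\SL_2^4$. So the inner sum is $O(Q^{-3/2})$. For the other $O(Q^2)$ triples it is $O(Q^{-1})$. This proves \eqref{meansq}.

Next we pass from the mean to each point. Let $S$ be the open set of quadruples that remain isolated. Then $Q^n\mathcal T(s)$ is a multiplicative character sum in $2n$ variables $x_i,t_i$, whose factors are differences of these variables and the $s_i$. Split it according to the pattern of coincidences among all these points. Each piece is a family over $S$ of configuration spaces of $\PP^1$ minus disjoint sections. On it the summand is either zero or the trace of a lisse Kummer sheaf.

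The moduli of stable pointed rational curves give a smooth compactification of each family, with relative normal crossings boundary \cite{Kn}. Kummer sheaves are tame, so their direct images with compact support are lisse on $S$ \cite[4.7.1]{K1}. Thus $Q^n\mathcal T$ is the trace function of $\sum m_i\mathcal F_i$, with non-zero integers $m_i$ and distinct irreducible lisse sheaves $\mathcal F_i$. These are pure by \cite{De}.

Let $w$ be the largest weight. By the trace formula and \cite{De}, the mean of $Q^{2n-w}|\mathcal T|^2$ over $S(\F)$ has a Ces\`aro limit over the degree of $\F$. This limit is the sum of $m_i^2$ over the $\mathcal F_i$ of weight $w$. Hence \eqref{meansq} forces $w\le2n$.

At our given point, $Q^n\mathcal T(s)$ is therefore $O(Q^n)$ over all extensions. So each Frobenius eigenvalue of this sum which survives cancellation has modulus at most $p^n$. There are at most $n^{O(n)}$ eigenvalues by \cite[Theorem 12]{K3}, and (3) follows.
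\end{proof}

\begin{proof}[Proof for $e=2$]
Sum first over the lifts of $(x_i,t_i)\bmod p$. This bounds $|\Tr\prod K_{s_i}|$ by the number of $\F_p$-rational critical points of
\[
\Phi=\prod_{i\bmod n}\frac{(x_i-s_i)(x_i-s')(t_{i+1}-t_i)}{(x_i-t_i)(x_i-t_{i+1})}
\]
on the part of $(\PP^1)^{2n}$ where no factor vanishes. Here we use a general projective coordinate over $\overline\F_p$, in which $s'$ is the former point $\infty$.

Let $\iota_i$ be the involution of $\PP^1$ which fixes $x_i$ and exchanges $s_i$ and $s'$. Let $x_i^*$ be its other fixed point, and put $\varpi_i(t)=(t-x_i)^{-1}-(t-x_i^*)^{-1}$. The critical equations in $x_i$ and $t_{i+1}$ become
\[
t_{i+1}=\iota_i(t_i),\qquad\varpi_i(t_{i+1})+\varpi_{i+1}(t_{i+1})=0.
\]
The second uses $2/(t-\iota_it)=1/(t-x_i)+1/(t-x_i^*)$. For fixed $t$, $\varpi_i(t)$ is a non-constant rational function of $x_i$ of degree at most two. So $(x_i,t_{i+1})$ determines $(x_{i+1},t_{i+2})$ up to two choices. In particular $|\Tr K^n|\le(p+1)^22^n$ for all $n$, whence $\|K\|\le2$.

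For (3), B\'ezout's theorem gives the bound $9^n$ once we know that the critical locus is finite. Suppose it contains a curve, and pass to the smooth completion. Let $s_i$ be isolated. If $x_i$ is non-constant, it takes the value $s_i$ at some point. Add the equations $\partial_z\Phi/\Phi=0$ over all variables $z$ which take the value $s_i$ there. Terms joining two such variables cancel, and all remaining terms are regular at the point except $1/(x_i-s_i)$. This is impossible, so $x_i$ is constant.

By hypothesis, two cyclically adjacent entries $s_i,s_{i+1}$ are isolated. If $t_{i+1}$ were non-constant, we would have $\varpi_i=-\varpi_{i+1}$ identically. Then $\iota_i=\iota_{i+1}$ and $s_i=s_{i+1}$, a contradiction. So $x_i$ and $t_{i+1}$ are constant. All variables are then constant by the previous paragraph. This proves (3).

Finally, the $(p-1)^2$ primitive characters $\psi$ are eigenvectors of $K$. The eigenvalue $\sum_\lambda K(1,\lambda)\psi(\lambda)$ is a sum of terms of modulus one, indexed by the solutions in $\F_p$ of
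\[
\lambda=x^2,\qquad x/(x^2-1)=\ell.
\]
Here $\psi=\chi^\ell$ on $1+p\Z$. There are no solutions for $p/2+O(1)$ values of $\ell$, and two solutions $x,-1/x$ for $p/2+O(1)$ values. In the latter case, twisting $\psi$ by a character $\xi$ modulo $p$ multiplies the ratio of the two terms by $\xi(x^4)$. Only $O_j(1)$ elements $x$ have order at most $j$. Hence this ratio equidistributes as $p\to\infty$, and we get the second law.
\end{proof}

\section{A Bilinear Inequality}

We return to cube-free $q$. For a function $\xi$ on pairs of non-zero integers, set
\[
\|\xi\|^2=\sum_m\Big(\sum_{ad=m}(a,d,q)^{1/2}|\xi(a,d)|\Big)^2.
\]
Since $(a,d,q)^2$ divides $ad$, an Euler product gives
\begin{equation}\label{norm}
\|\xi\|^2\ll C_0^\nu(\log2N)^4\qquad\text{if }\xi\ll|ad|^{-1/2}\text{ is supported on }|ad|\le N.
\end{equation}

\begin{proposition}\label{bilinear}
Let $\mathcal B=\sum_\gamma K(\gamma)\xi(a,d)\overline{\eta(b,c)}$.
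\begin{enumerate}
\item If $ad$ and $bc$ each lie in an interval of length $N$ on the supports, then $\mathcal B\ll C_0^\nu(1+N/q)\|\xi\|\|\eta\|$.
\item If $|ad|,|bc|\le q/Y$ on the supports, where $\LL^8\le Y\le q$, then
\[
\mathcal B\ll\LL\Big(\frac{2\LL}{\log Y}\Big)^{C_0\nu}\exp\Big(-c_0\frac{(\log Y)^2}\LL\Big)\|\xi\|\|\eta\|.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Define vectors in $\ell^2(\PP_q)$ by
\[
\mathbf e_{a,d}=q^{-1/2}\sum_{\substack{x\bmod q\\(a,x,q)=1}}e(dx/q)\,\mathbf 1_{(a:x)}.
\]
A check at each prime power gives $\|\mathbf e_{a,d}\|^2\le(a,d,q)$. The vector $\mathbf e_{a,d}$ is an eigenvector of the translations, with frequency $ad$. So vectors with different $ad\bmod q$ are orthogonal. Parts (1) and (3) of Lemma \ref{K} give
\begin{equation}\label{intertwine}
\sum_{t,t'}\mathbf e_{a,d}(t)K_s(t,t')\overline{\mathbf e_{b,c}(t')}=e\big(s(ad-bc)/q\big)K(\gamma).
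\end{equation}
Part (1) now follows from $\|K\|\le C_0^\nu$.

For (2) put $H=Y^{1/2}$. Let $w$ be smooth, even, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Set
\[
X=\sum_{s\in\Z}c_sK_s,\qquad c_s=H^{-1}\widehat w(s/H).
\]
Then $X^*=\pm X$, and the sum of $|c_s|$ over a residue class modulo $g$ is $O(1/\min(g,H))$. Let $n$ be the least even integer with $n\ge16\LL/\log Y$. We claim that
\begin{equation}\label{schatten}
\|X\|_n\le n^{C_0\nu}.
\end{equation}

Expand $\Tr X^n$. For given $s_1,\dots,s_n$, let $g$ be the product of the primes $p\mid q$ at which the hypothesis of Proposition \ref{local}(3) fails. That proposition gives $|\Tr\prod K_{s_i}|\le n^{C_0n\nu}g^2$. For each $p\mid g$, at least $n/4$ entries are congruent modulo $p$ to an earlier entry.

Fix $g$ and these coincidences, in one of $n^{O(n\nu)}$ ways. Each $s_j$ is then determined by its predecessors modulo some $g_j\mid q$, with $\prod g_j\ge g^{n/4}$. As $\min(g_j,H)\ge g_j^{(\log H)/\LL}$, such tuples have total weight at most $C_0^ng^{-2}$. This proves \eqref{schatten}.

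Choose $P\ge Y^{1/4}$ primes $r\le H/4$ not dividing $q$. Let $U$ and $V$ be the matrices whose columns, indexed by $r$, are $\sum\xi(a,d)\mathbf e_{a,rd}$ and $\sum\eta(b,c)\mathbf e_{b,rc}$. The frequencies $rad$ are non-zero integers of size at most $q/(4H)$. Each therefore occurs in $O(\LL)$ columns, and $\|U\|^2\ll\LL\|\xi\|^2$. The same holds for $V$.

By \eqref{intertwine} and Poisson summation, every diagonal entry of $U^{\mathsf T}X\overline V$ equals $\mathcal B$, because $K(a,b,rc,rd)=K(\gamma)$. Hence
\[
P^{1/n}|\mathcal B|\le\|U^{\mathsf T}X\overline V\|_n\ll\LL\,n^{C_0\nu}\|\xi\|\|\eta\|.\qedhere
\]
\end{proof}

\section{A Weighted Large Sieve Inequality}

Let $\mathcal X$ be the space of unimodular lattices in $\R^2$, with its invariant probability measure. For $t\in\PP_q$, let $\Lambda_t$ be the lattice of integer vectors which lie on the line $t$ modulo $q$. For a smooth function $E$ on $\mathcal X$, put $\mathbf E(t)=E(q^{-1/2}\Lambda_t)$. Let $\mathcal S(E)$ be the largest sup norm of a Lie derivative of $E$ of order at most two, in a fixed basis.

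\begin{proposition}\label{sieve}
If $E$ has mean zero and $|K|=(K^*K)^{1/2}$, then
\[
q^{-1}\langle|K|\mathbf E,\mathbf E\rangle\ll e^{-c_0\nu}\|E\|_{L^2}^2+q^{-1/30}\mathcal S(E)^2.
\]
\end{proposition}

\begin{proof}
We first majorize $|K|=\bigotimes|K_{p^e}|$ by a sum of operators of smaller level. Since $5^5/4^4>12$, we can fix $r$ with $\binom{5r}r\ge2\cdot12^r$. List the factors $p^e\,\|\,q$ with $p$ large in increasing order, and cut the list into groups of $5r$. Discard the last complete group and any leftover factors. Only $O(1)$ factors of $q$ are left out. Any choice of at most $2r$ factors from each remaining group has product at most $q^{2/5}$.

Let $x_1,\dots,x_{5r}$ be singular values at the factors of one group. Put $\tilde x_i=x_i$ if $x_i\ge1$. Otherwise let $\tilde x_i$ independently be $1$ with probability $x_i$, and $0$ otherwise. Set $U_i=\tilde x_i^{5/2}$ if $\tilde x_i>0$. If $\tilde x_i=0$, give $U_i$ the constant value which makes $\EE U_i=0$ when $x_i$ is distributed as in Proposition \ref{local}(2). Then $U_i\ll1$, and by Cauchy--Schwarz
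\[
\EE U_i^2\le\frac{\EE\max(x_i,x_i^5)}{\EE(1-x_i)_+}\le12.
\]
Let $e_r$ be the elementary symmetric polynomial. The inequality of the means gives $\prod\tilde x_i\le\binom{5r}r^{-2}e_r(U)^2$, and this is trivial if some $\tilde x_i$ vanishes. Averaging over the $\tilde x_i$ gives a majorant of $\prod x_i$. It is a sum of bounded functions of at most $2r$ variables each. Its mean for independent $x_i$ is at most $12^r/\binom{5r}r\le1/2$.

Multiplying over the groups, we obtain an operator $P$ with $|K|\le C_0P$. It is a sum of $q^{o(1)}$ terms $\Psi\otimes1$, where $\Psi$ acts on $\ell^2(\PP_{q_1})$ and
\[
q=q_1q_2,\qquad(q_1,q_2)=1,\qquad q_1\le q^{2/5},\qquad\|\Psi\|\le q^{o(1)}.
\]

We evaluate each term by equidistribution. Let $T_n$ average over the rescaled sublattices with quotient $\Z/n\Z$. By Kim and Sarnak \cite{KS}, if the exponents of $n$ are bounded, then $T_n$ has norm at most $C_0^{\nu(n)}n^{-25/64}$ on functions of mean zero on $\Gamma_0(N)\backslash\SL_2(\R)$, for $(N,n)=1$.

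For $t,t'\in\PP_q$, let $n$ be the least divisor of $q$ with $t\equiv t'\pmod{q/n}$, and put $\mathcal C(t,t')=\langle T_{n^2}E,E\rangle$. This is the covariance matrix of the functions $g\mapsto E(q^{-1/2}\Lambda_tg)$ on $\Gamma(q)\backslash\SL_2(\R)$. In particular it is positive semi-definite.

For $t,t'\in\PP_{q_1}$, let $\rho(t,t')$ be the mean of $\mathbf E(t,t_2)\overline{\mathbf E(t',t_2)}$ over $t_2\in\PP_{q_2}$. Pairs of unimodular lattices in the relative position of $t,t'$ form the space $\Gamma_0(n^2)\backslash\SL_2(\R)$. The number $\rho(t,t')$ is a value of $T_{q_2}$ applied to the function $E(\Lambda')\overline{E(\Lambda'')}$ on this space. That function has mean $\langle T_{n^2}E,E\rangle$.

Apply Sobolev's inequality on a fixed neighbourhood of $\Z^2\in\mathcal X$, sum over $t,t'$, and extend the integral to all of $\mathcal X$. The spectral gap gives
\[
\sum_{t,t'\in\PP_{q_1}}\big|\rho(t,t')-\langle T_{n^2}E,E\rangle\big|^2\ll q^{o(1)}q_1^2q_2^{-25/32}\mathcal S(E)^4.
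\]
Now $\|\Psi\|_2\le q^{o(1)}q_1^{1/2}$ and $q_1^{1/2}q_2^{-25/64}\le q^{-11/320}$. Therefore
\[
q^{-1}\langle P\mathbf E,\mathbf E\rangle=q^{-1}\Tr(P\mathcal C)+O\big(q^{-1/30}\mathcal S(E)^2\big).
\]

Write $\ell^2(\PP_q)=\bigoplus_{d\mid q}V_d$, where $V_d$ is the new space of level $d$. As $\mathcal C(t,t')$ depends only on $n$, the matrix $\mathcal C$ is scalar on each $V_d$. The quantity $|\PP_q|^{-1}\Tr(\mathcal C|V_d)$ is at most the mean of $\mathcal C(t,t')$ over $t\equiv t'\pmod d$. This in turn is at most $\|E\|_{L^2}^2\prod_{p\mid q/d}C_0p^{-3/4}$.

The normalized trace of $P$ on $V_d$ is a product over the groups. A group prime to $q/d$ contributes at most $1/2$, and any other contributes $O(1)$. Summing over $d$, we get
\[
q^{-1}\Tr(P\mathcal C)\ll2^{-\nu/(5r)}\|E\|_{L^2}^2\prod_{p\mid q}(1+C_0p^{-3/4})\ll e^{-c_0\nu}\|E\|_{L^2}^2.\qedhere
\]
\end{proof}

\section{The Error Terms: Dual Moment}

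Fix the signs of $a,b,c,d$ in \eqref{dual}. By smooth dyadic partitions, cut the sum into blocks on which $|a|,|b|,|c|,|d|,\delta$ have sizes $A,B,C,D,\Delta$. Then $h\asymp H:=\Delta\sqrt{ABCD}$. Define the \emph{distance} of a block by
\[
x=\max\Big(1,\ |\log\Delta|,\ \max_{N\in\{A,B,C,D\}}\big|\log(N/\sqrt q)\big|\Big).
\]
By \eqref{J}, the dyadic piece of $J_u(y)\delta^{-u}$ equals $\int g(t)|ad/bc|^{it}\,dt$, where
\begin{equation}\label{separate}
\int|g(t)|(1+|t|)^j\,dt\ll_je^{-|u|/2}m(\Delta)\Delta^{-\real u}(1+1/\Delta)^j.
\end{equation}
This separates all four variables.

\begin{lemma}\label{blocks}
Put $\mathcal E=TC_0^\nu(x+\LL)^{C_0}e^{C_0\sigma x}$. A block at distance $x$ contributes $O(\mathcal E)$ to $\mathcal D$. Its contribution is also
\[
\ll\mathcal E\,(2+\LL/x)^{C_0\nu}\exp\big(-c_0\min(x,x^2/\LL)\big).
\]
\end{lemma}

\begin{proof}
Take $\real u=2\sigma$ if $H\le q$, and $\real u=3$ otherwise. Cut the ranges of $ad$ and $bc$ into intervals of length $H$. Each interval for one product interacts with $O(1)$ intervals for the other. By \eqref{separate}, Proposition \ref{bilinear}(1), Cauchy--Schwarz and \eqref{norm}, the block contributes
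\[
\ll\mathcal E\min(\Delta,1/\Delta)^{1/2}(1+H/q)^{-1}.
\]
This proves the first bound.

Put $Y=e^x$ and $Z=\exp(\eta_0\min(x,x^2/\LL))$, where $\eta_0$ is a small constant. For the second bound we may now assume $x\ge\sqrt\LL$, $1/Z\le\Delta\le Z$ and $H\le qZ$. Then $AD,BC\ll qZ^2$ and $Z^{-2}\ll AD/BC\ll Z^2$. By Lemma \ref{K}(1) we may assume $A\le D$ and $B\le C$. One of the four sides attains the distance $x$, so $AB\ll qZ^3/Y$.

If $AD\le qY^{-1/2}$, apply Proposition \ref{bilinear}(2) with $Y^{1/4}$. Otherwise apply Poisson summation in $(c,d)$. By Lemma \ref{K}(3), the result is a sum of $K(a,b,c',d')$. Put $\Xi=(|c'|D+|d'|C)/q$. The new weight and its logarithmic derivatives of order at most five are
\[
\ll\mathcal EZ^{C_0}\frac{\sqrt{CD}}{q\sqrt{AB}}(1+\Xi)^{-10}.
\]
When $c'd'\ne0$, this is $\ll\mathcal EZ^{C_0}|abc'd'|^{-1/2}(1+\Xi)^{-9}$, and we have
\[
|ad'|,\ |bc'|\ll q\,\Xi\,Z^5Y^{-1/2}.
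\]
Cut $c'$ and $d'$ dyadically, and separate variables by Fourier inversion. For $\Xi\le Y^{1/8}$ use Proposition \ref{bilinear}(2) with $Y^{1/4}$. For larger $\Xi$, part (1) saves a power of $Y$.

If $d'=0$, then $|K|\le|R_q(a)|/q$, and $K=0$ if also $c'=0$. These terms contribute $O(\mathcal EZ^{C_0}/D)$, and $D\ge\sqrt q\,Y^{-1/4}\gg Y^{1/4}Z^{-2}$. The terms with $c'=0$ are treated in the same way. In every case the saving absorbs $Z^{C_0}$ if $\eta_0$ is small enough.
\end{proof}

\begin{proposition}\label{dualbound}
In Proposition \ref{formula}, if $\sigma\ll1/\LL$ then $\mathcal D\ll e^{-c_0\nu}\LL^2(\log\LL)^4$.
\end{proposition}

\begin{proof}
Let $W=B_0\sqrt{\nu\LL\log(2\LL/\nu)}$, with $B_0$ a large constant. Then $W=o(\LL)$, since $\nu=o(\LL)$. By Lemma \ref{blocks}, the blocks with $x>W$ contribute $O(e^{-\nu})$.

In the other blocks take $\real u=2\sigma$ and apply \eqref{separate}. Their sum becomes $\int S(f,f')\,d\mu(u,t)$, where
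\[
S(f,f')=\frac1q\sum_\gamma K(\gamma)f\Big(\frac{(a,b)}{\sqrt q}\Big)f'\Big(\frac{(c,d)}{\sqrt q}\Big)
\]
and
\[
\int(1+|u|)^2\,d|\mu|\ll(\log\LL)(\log2T),\qquad\int(1+|u|+|t|)^6\,d|\mu|\ll e^{C_0W}.
\]
Both $f$ and $f'$ are supported in a quadrant and have the form
\[
|v_1|^{-1/2+z_1}|v_2|^{-1/2+z_2}\,\omega(|v_1|)\,\omega(|v_2|).
\]
Here $\real z_j\ll1/\LL$, $z_j\ll1+|u|+|t|$ and $z_1+z_2=\pm\alpha_2-u$. The cutoff $\omega$ is supported in $[e^{-2W},e^{2W}]$ and has bounded logarithmic derivatives.

Replace $f$ by $f_0(v)=f(v)-e^{5W}f(e^{5W}v)$, and $f'$ by the analogous $f_0'$. The three sums added in this way have $|ad|,|bc|\le qe^{-W}$. They are $O(e^{-\nu})$ by Proposition \ref{bilinear}(2).

Now $\int_0^\infty f_0(rv)\,dr=0$ for every $v\neq0$. Hence $G(v)=\sum_{j\ge1}f_0(jv)$ is bounded by the variation of $f_0$ along a ray. Together with the trivial estimate, this gives
\[
G(v)\ll\min\big(e^{C_0W}(1+|u|),\ W|v_1v_2|^{-1/2}\big).
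\]
Also $G$ is supported where $|v|\ll e^{2W}$ and $|\log|v_1/v_2||\le4W$. Therefore $\|G\|_{L^2}\ll W^2(1+|u|)$.

Let $E(\Lambda)$ be $\sum_{v\in\Lambda}f_0(v)$ minus its mean over $\mathcal X$. The sum equals the sum of $G$ over the primitive vectors of $\Lambda$. For bounded $G$ of compact support, such a sum has variance $O(\|G\|_{L^2}^2)$ \cite[Theorem 1]{KY}. So $\|E\|_{L^2}\ll W^2(1+|u|)$.

The Lie derivatives of $f_0$ also have integral zero along rays. A unimodular lattice has $O(\rho^2)$ primitive vectors of length at most $\rho$, for $\rho\ge1$. It follows that $\mathcal S(E)\ll e^{C_0W}(1+|u|+|t|)^3$.

Define $E'$ from $f'_0$ in the same way. By Lemma \ref{K}(4), neither constants nor vectors that are imprimitive modulo $q$ contribute to the right side of
\[
S(f_0,f'_0)=q^{-1}\sum_{t,t'\in\PP_q}\mathbf E(t)K(t,t')\mathbf E'(t'),
\]
so this identity holds. Since $K$ is normal, Cauchy--Schwarz and Proposition \ref{sieve} give
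\[
S(f_0,f_0')\ll e^{-c_0\nu}W^4(1+|u|)^2+q^{-1/70}(1+|u|+|t|)^6.
\]
Integrate against $\mu$, and absorb the powers of $\nu$ by decreasing $c_0$.
\end{proof}

\begin{proof}[Proof of the Main Theorems for $\kappa\ge4$]
Both $M$ and $\mathcal P$ are holomorphic. By the maximum principle in $\alpha_1$, on a circle of radius $O(1/\LL)$, we may assume $|\alpha_1\pm\alpha_2|\ge1/\LL$. Apply Proposition \ref{formula} to \eqref{hol}. Theorem \ref{main} then follows from Proposition \ref{dualbound}.

For Theorem \ref{offline}, use the first bound of Lemma \ref{blocks} when $x\le\sigma\LL$, and the second otherwise. The factors depending on $\nu$ are $q^{o(1)}$, and $C_0\sigma x-c_0x^2/\LL\le O(\sigma^2\LL)$. For small $\sigma_0$ the blocks with $x\ge\LL$ contribute $O(1)$. Hence $\mathcal D\ll q^{O(\sigma^2)}$.
\end{proof}

\section{The Case of Weight Two}

For $\kappa=2$ the family \eqref{hol} is not admissible. We truncate it, and control the Maass forms that then appear by positivity. If $\epsilon=-1$ then $M(0)=\mathcal P(0)=0$. So choose $\kappa\in\{0,2\}$ with $\epsilon=1$. The case $\kappa=0$ is needed only for Corollary \ref{dirichlet}.

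With $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$, define $k_u$ by
\[
\widehat k_u(t)=\pi e^{-t^2-1/4}\,G(u,t)\prod_\pm\Gamma_\R\big(\tfrac{1+\kappa}2+u\pm it\big).
\]
Here $G=1$ if $\kappa=2$, and $G=\prod_\pm((\frac12\pm u)^2+t^2)$ if $\kappa=0$. For $\real u\ge-1/4$, this function is holomorphic and rapidly decaying in $|\imag t|\le6/5$. Selberg inversion \cite{Hej} gives $k_u\prec e^{-|u|}|\z|^{-17/5}$, so $k$ is admissible with $T=1$.

We claim that every term of $M(k;0)$ is non-negative. In weight $0$, $\widetilde\Pi_F(0)$ vanishes unless $F\otimes\chi$ is even, and it vanishes for constant $F$. In weight $2$, either $F$ is holomorphic with $t_F=i/2$, or $F$ is a multiple of $y(i\partial_x+\partial_y)F_0$ with $F_0$ of weight $0$. In the latter case $\widetilde\Pi_F(0)$ vanishes unless $F_0\otimes\chi$ is odd.

So every $F$ which contributes has a twist with root number $1$ and with the gamma factor appearing in $\widehat k_u$. Its contribution is
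\[
|\widetilde\Pi_F(0)|^2\,\widehat k_0(t_F)\,L(\tfrac12,F\otimes\chi).
\]
This is non-negative by \cite{Guo} for cusp forms, and directly for Eisenstein series.

Average Proposition \ref{formula} over $\alpha=(\alpha_1,0,0)$ with $|\alpha_1|=1/\LL$. Writing $\mathcal R$ as an integral over $|u|=2/\LL$ shows that it is $O(\LL^3)$. With Proposition \ref{dualbound} we obtain
\begin{equation}\label{maass}
M(k;0)\ll\LL^3.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} for $\kappa=2$]
Let $T=(e^\nu\LL)^5$. Put $\mu=\z^{-2}$ and $\mu_T=\z^{-2}w(|\z|^2/T)$, with $w$ as in the proof of Proposition \ref{bilinear}. Let $k_u^T=\mu_T*k_u$ be the kernel of the composed operator. Since $\widehat k_u(i/2)=(2\pi)^{-u}\Gamma(1+u)$, we have $\mu*k_u=k_u^{\rm hol}$.

Let $3/2\le a\le3$. Consider a hyperbolic circle whose radius corresponds to $|\z|=r_1$ and whose centre lies at $|\z|=r_2$. The mean of $|\z|^{-a}$ over it is $O(\max(r_1,r_2)^{-a}\min(r_1,r_2)^{a-2})$. Hence $|\z|^{-a}*|\z|^{-17/5}\ll|\z|^{-a}$. Apply this to
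\[
\mu_T\ll\min(|\z|^{-2},T^{1/2}|\z|^{-3}),\qquad\mu-\mu_T\ll T^{-1/4}|\z|^{-3/2},
\]
letting derivatives fall on $k_u$. It shows that $k^T$ is admissible, and that
\[
k_u^T-k_u^{\rm hol}\prec T^{-1/4}e^{-|u|}|\z|^{-3/2}.
\]
The functional $\mathcal R$ is linear in $k$. Averaging over $\alpha_1$ as before, we find
\[
M(k^T;0)=\mathcal P(0)+O\big(T^{-1/4}\LL^3+e^{-c_0\nu}\LL^2(\log\LL)^4\big).
\]

On the spectral side, $\widehat\mu(i/2)=\pi$ and $\widehat\mu(t)=0$ for $|\imag t|<1/2$. Estimating the tail $\mu-\mu_T$ gives $\widehat\mu_T(i/2)=\pi+O(1/T)$, and $\widehat\mu_T(t)\ll T^{-1/5}$ for $|\imag t|\le1/4$. By Selberg's eigenvalue bound, the latter range contains all non-holomorphic $F$. Positivity and \eqref{maass} now give $M(k^T;0)=M(0)+O(T^{-1/5}\LL^3)$. This error is $O(e^{-\nu}\LL^2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dirichlet}]
In \eqref{maass} keep only the Eisenstein series at the cusp $0$. In weight $0$ it is
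\[
\frac{q^{-s}}{2L(2s,\overline\chi^2)}\sum_{c,d}\frac{\overline\chi^2(c)\,y^s}{|cz+d|^{2s}},
\]
and in weight $2$ it is the normalized raising of this series. Its Fourier expansion gives
\[
\int_\R\frac{|L(1/2+it,\chi)|^6}{|L(1+2it,\chi^2)|^2}\,e^{-2t^2}\,dt\ll q\LL^3.
\]
We have $L(1+2it,\chi^2)\ll\log(q(2+|t|))+1/|t|$. Hence the function
\[
g(s)=L(\tfrac12+s,\chi)^6\,e^{3s^2}\,s^2(s+1/\LL)^{-2}
\]
satisfies $\int|g(\sigma+it)|\,dt\ll q\LL^5$ for $\sigma=0$. By convexity the same holds for $0\le\sigma\le1$. Subharmonicity then gives $g(s)\ll q\LL^6$ on $\real s=1/\LL$. So $e^{s^2}L(1/2+s,\chi)\ll q^{1/6}\LL$ on that line, and also on $\real s=-1/\LL$ by the functional equation. The maximum principle completes the proof.
\end{proof}

\end{document}
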